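\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,cite}
\newcommand{\e}{\epsilon}
\newcommand{\D}{{\cal D}}
\newcommand{\Res}{\mathop{\rm Res}}
\newcommand{\vac}{|0\rangle}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf $W$ Algebra, Irregular Singularity, and $N=2$ Asymptotically Free Quivers}

\vskip 1cm
\textbf{Abstract}
\end{center}

\begin{quote}
We quantize the irregular singularities of Hitchin's equation which describe four dimensional $N=2$ quivers of $A$ type. For all ranks and all numbers of fundamentals allowed by asymptotic freedom, we prove that the instanton sum of a quiver tail obeys explicit $W_N$ Ward identities whose classical limit is the Hitchin singularity. These sums span all solutions of the identities, and each of them is fixed uniquely by a recursion in the $W$ algebra. This proves the AGT relation for every asymptotically free or conformal $A$ type quiver, for generic $\e_1,\e_2$ and to all instanton orders.
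\end{quote}

\section{Introduction}

The $N=2$ theories obtained from the six dimensional $A_{N-1}$ theory on a punctured Riemann surface have two related descriptions. Their Seiberg-Witten curve is the spectral curve of a Hitchin system \cite{Gaiotto1,GMN}, and their instanton partition function \cite{Nek} is expected to be a conformal block of the $W_N$ algebra \cite{AGT,Wyllard}. The first description is the classical limit of the second, with the $W$ currents becoming the coefficients of the spectral curve. A singularity of the Higgs field should therefore be the classical limit of a set of conditions on a state of the $W$ algebra.

Nanopoulos and Xie \cite{NX} found the singularities needed for the general asymptotically free $A$ type quiver. Each quiver tail gives an irregular singularity made of blocks with fractional pole orders, together with a degenerate pattern of masses. They read this form from the brane curve \cite{Witten}, tested it by counting the dimension of the Coulomb branch, and asked for the corresponding irregular states.

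Several parts of this problem have been solved. For a single gauge group, the states were proposed in \cite{Gaiotto2} for $SU(2)$, the pure $U(N)$ case was proved in \cite{SV,MO}, and fundamentals were added in \cite{KT,MRZ}. For conformal quivers with equal ranks, the bifundamental is known to be a vertex operator \cite{FL,Negut1,Negut2,FOS}. For conformal tails with unequal ranks, a dictionary was proposed and tested in \cite{KMST,DP}. Irregular states of higher rank were defined by a recursion in \cite{GT} for the Virasoro algebra, where existence and uniqueness are now proved \cite{Nagoya}, and unramified $W_3$ states were obtained from collisions in \cite{KMShT}. On the gauge theory side, the curves of all these quivers were derived from instanton counting \cite{NP} and deformed to $qq$-characters \cite{qq,KP,BMZ}. One expects to reach the general quiver from the conformal one by Higgsing and decoupling, but this does not say which $W_N$ conditions define the resulting state. To our knowledge, such conditions have not been given for a general tail.

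In this work we solve the problem for all the quivers of \cite{NX}. We prove three statements, whose precise form is in section 5.

(A) The instanton sum of any tail obeys a set of $W_N$ Ward identities. At $\e_1=\e_2=0$ these identities are equivalent to the eigenvalue behavior found in \cite{NX}.

(B) The identities are complete. Their solution space is dual to the polynomial ring in the Casimirs of the inner gauge groups, and the instanton sums span it level by level. This is the quantum form of the dimension count in \cite{NX}.

(C) The instanton sum is the unique solution of a recursion of the type introduced in \cite{GT}, which adds one node at a time and uses only the $W$ algebra.

The partition function of the full quiver is then the Shapovalov pairing of two such states.

Our main tool is the factorization of the quantum Miura operator into raising, diagonal and lowering parts. It is due to Negu\c t \cite{Negut2} in the $q$-deformed setting, and is closely related to the Lax operator of Nazarov and Sklyanin \cite{NS,Mickler}. We give a short derivation of the version we need. The new step is that a bifundamental between groups of different ranks multiplies the lowering part by a first order factor.

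The plan is the following. In section 2 we review the singularities, the instanton sums and the two known facts about the $W$ algebra which we use. In section 3 we factorize the Miura operator and find the effect of a bifundamental. In section 4 we recover the $SU(2)$ states. In section 5 we state and prove the results for the general quiver, and in section 6 we conclude. Appendix I contains the calculation needed for uniqueness.

\section{Review of Irregular Singularities and Instanton Counting}

A tail is a chain $U(k_1)-\dots-U(k_r)$ with $k_r=N$, with bifundamentals between adjacent nodes and $d_\alpha$ fundamentals on node $\alpha$. We put $k_0=0$ and require
\begin{equation}
p_\alpha=k_\alpha-k_{\alpha-1}-\sum_{\beta\geq\alpha}d_\beta,\qquad p_1\geq p_2\geq\dots\geq p_r\geq0. \label{p}
\end{equation}
The difference $p_\alpha-p_{\alpha+1}=2k_\alpha-k_{\alpha-1}-k_{\alpha+1}-d_\alpha$ is the beta function coefficient of node $\alpha$. Every asymptotically free or conformal $A$ type quiver consists of two tails glued at a node of maximal rank, since the fundamentals of that node can be divided so that $p_r\geq0$ on both sides.

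Node $\alpha$ has a coupling $q_\alpha$, Coulomb parameters $a^{(\alpha)}$, and a monic polynomial $P_\alpha(v)$ whose roots are its $d_\alpha$ masses. As usual we use unitary groups, and the traces of the $a^{(\alpha)}$ carry the bifundamental masses of the $SU$ quiver. Define
\begin{equation}
\xi_\alpha=q_\alpha\cdots q_r,\qquad g_\alpha(v)=\prod_{\beta\geq\alpha}q_\beta P_\beta(v),\qquad
\Delta(z)=\prod_{\alpha:\,p_\alpha=0}\Big(1-{\xi_\alpha\over z}\Big).
\end{equation}
In the description of \cite{NX}, with the trace of the Higgs field restored, there are simple punctures at the zeros of $\Delta$. Near $z=0$ the eigenvalues $v/z$ of the Higgs field $\Phi$ are given by
\begin{equation}
\begin{array}{ll}
v=\omega\,(\xi_\alpha/z)^{1/p_\alpha}+m_\alpha+\dots,&\omega^{p_\alpha}=1,\ \mbox{for each $p_\alpha>0$},\\[3pt]
v=m+O(z),&\mbox{$\beta$ times for each mass $m$ on node $\beta$}.
\end{array}\label{higgs}
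\end{equation}

We now turn to instanton counting. The parameters $\e_1,\e_2$, the masses and the Coulomb parameters are independent variables, and instanton sums are formal power series in the couplings. We write $\e=\e_1+\e_2$, $\kappa=-\e_1\e_2$, $\rho=\kappa/\e$ and
\begin{equation}
S(u)={(u-\e_1)(u-\e_2)\over u(u-\e)}=1+{\rho\over u}-{\rho\over u-\e}=S(\e-u). \label{S}
\end{equation}
A fixed point for $U(k)$ is a $k$-tuple $\lambda$ of Young diagrams with $|\lambda|$ boxes in total. The box $(s,t)$ of the $i$th diagram has content $\chi=a_i+(s-1)\e_1+(t-1)\e_2$. For a function $f$ we write $f[\lambda]=\prod_{\square\in\lambda}f(\chi_\square)$. Put $A(v)=\prod_i(v-a_i)$ and
\begin{equation}
y_\lambda(v)=A(v)\prod_{\square\in\lambda}S(v-\chi_\square)=A(v)\Big(1-{\kappa|\lambda|\over v^2}+O(v^{-3})\Big). \label{y}
\end{equation}
The zeros of $y_\lambda$ are the contents of the addable boxes, its poles are at $\chi+\e$ for the removable boxes, and all are simple. For an addable box define the nonzero numbers
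\begin{equation}
\gamma^-_{\lambda,\square}=\Res_{v=\chi_\square}{1\over y_\lambda(v)},\qquad
\gamma^+_{\lambda,\square}=\rho\,y_\lambda(\chi_\square+\e).
\end{equation}
Up to signs absorbed in the couplings, Nekrasov's weights $Z_\lambda$ for the vector multiplet and $B(\lambda,\mu)$ for the bifundamental equal $1$ on empty diagrams and obey
\begin{equation}
{Z_{\lambda+\square}\over Z_\lambda}={\gamma^-_{\lambda,\square}\over\gamma^+_{\lambda,\square}},\qquad
{B(\lambda+\square,\mu)\over B(\lambda,\mu)}=y_\mu(\chi_\square+\e),\qquad
{B(\lambda,\mu+\square)\over B(\lambda,\mu)}=y_\lambda(\chi_\square). \label{weights}
\end{equation}

On the conformal field theory side, take $k$ currents $\phi_i(z)=\sum_n\phi_{i,n}z^{-n}$ with
$[\phi_{i,m},\phi_{j,n}]=\kappa m\,\delta_{ij}\delta_{m+n,0}$ and $\phi_{i,0}=a_i$. They act on a Fock space with vacuum $\vac$. Let $J=\sum_i\phi_i$, with modes $J_n$. We set $v=\e z\partial_z$, so that $z^{-1}f(v)=f(v+\e)z^{-1}$. The quantum version of $\det(v-z\Phi)$ is the Miura operator
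\begin{equation}
\D=(v-\phi_1)\cdots(v-\phi_k)=v^k+\sum_{j=1}^kv^{k-j}W^{(j)}(z)=\sum_nW_n(v)z^{-n}.
\end{equation}
We also need the operator $H$ defined by
\begin{equation}
\kappa H=\sum_i\Big[{(:\!\phi_i^3\!:)_0-a_i^3\over6}+{\e\over2}\sum_{n>0}(n-1)\phi_{i,-n}\phi_{i,n}\Big]
+\e\sum_{i>j}\sum_{n>0}n\,\phi_{i,-n}\phi_{j,n}. \label{H}
\end{equation}
The following two known facts are our input.

i) The currents $W^{(j)}$, of spin $j$, close under operator products and freely generate the algebra $W(gl_k)$. For generic parameters the Fock space is its Verma module, and is irreducible \cite{FLuk,SV,MO}.

ii) The Fock space is the localized equivariant cohomology of the instanton moduli spaces, with $H$ acting as the first Chern class of the tautological bundle \cite{SV,MO}. The fixed points give a basis $|\lambda\rangle$, of level $|\lambda|$, which can be normalized so that
\begin{equation}
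\begin{gathered}
H|\lambda\rangle=\sum_{\square\in\lambda}\chi_\square\,|\lambda\rangle,\\
J_{-1}|\lambda\rangle=\sum_{\square}\gamma^+_{\lambda,\square}|\lambda+\square\rangle,\qquad
J_1|\lambda\rangle=\sum_{\square}\gamma^-_{\lambda-\square,\square}|\lambda-\square\rangle.
\end{gathered}\label{pieri}
\end{equation}
These are the generalized Jack polynomials; see also \cite{Smirnov,BMZ}.

The state of a tail is the following vector in the completed Fock space of $N$ currents:
\begin{equation}
\Psi=\sum_{\lambda_1,\dots,\lambda_r}\ \prod_{\alpha=1}^rq_\alpha^{|\lambda_\alpha|}P_\alpha[\lambda_\alpha]
\prod_{\alpha=1}^{r-1}Z_{\lambda_\alpha}B(\lambda_{\alpha+1},\lambda_\alpha)\ |\lambda_r\rangle. \label{Psi}
\end{equation}
With the bilinear form $\langle\lambda|\mu\rangle=\delta_{\lambda\mu}Z_\lambda$, the partition function of the full quiver is
\begin{equation}
Z_{\rm inst}=\langle\Psi_{\rm right}|\Psi_{\rm left}\rangle. \label{Z}
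\end{equation}
The coupling of the middle node is the product of the two $q_r$. The orientation of a bifundamental is immaterial, since reversing it only shifts its mass by $\e$.

\section{Factorization of the Quantum Spectral Curve}

We first factorize $\D$. A prime denotes $z\partial_z$. Put
\[
K=H-{v(v-\e)\over2\e},\qquad
j_i(z)=\sum_{n>0}n\Big(\sum_{l>i}\phi_{l,-n}z^n+\sum_{l\leq i}\phi_{l,n}z^{-n}\Big).
\]
From these definitions and (\ref{H}),
\begin{align*}
[H,\phi_i]&=\ :\!\phi_i\phi_i'\!:+\tfrac\e2(\phi_i''-\phi_i')+\e j_i', & j_{i-1}-j_i&=\phi_i',\\
[H-K,\phi_i]&=\phi_i'v+\tfrac\e2(\phi_i''-\phi_i'), & j_{i-1}\phi_i-\phi_ij_i&=\ :\!\phi_i\phi_i'\!:.
\end{align*}
Together they give $(K-j_{i-1})(v-\phi_i)=(v-\phi_i)(K-j_i)$, and therefore
\begin{equation}
(K-j_0)\,\D=\D\,(K-j_k). \label{lax}
\end{equation}
Here $j_0$ contains only the creation modes of $J$, and $j_k$ only its annihilation modes.

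Define $L=1+\sum_{n>0}z^nL_n(v)$ and $U=1+\sum_{n>0}U_n(v)z^{-n}$ by
\begin{equation}
(K-j_0)L=LK,\qquad U(K-j_k)=KU. \label{LU}
\end{equation}
On $z^nX(v)$ the commutator with $K$ acts on $X$ as ${\rm ad}\,H-nv-n(n-1)\e/2$. For $n\neq0$ this is invertible over rational functions of $v$, so (\ref{LU}) is solved uniquely order by order. The operator $L_n$ raises the level by $n$, and $U_n$ lowers it by $n$. Their matrix elements are rational in $v,a_i,\e_1,\e_2$ and vanish at $v=\infty$. Between two states which differ by a box of content $\chi$,
\begin{equation}
L_1(v)=-{J_{-1}\over v-\chi},\qquad U_1(v)=-{J_1\over v-\chi}. \label{L1}
\end{equation}

By (\ref{lax}), the operator $Y=L^{-1}\D U^{-1}$ commutes with $K$. Hence it has only a $z^0$ term and commutes with $H$. On the vacuum it equals $A(v)$. To find its other eigenvalues, note that $E_\pm=J_{\pm1}-\rho z^{\pm1}$ commute with each $v-\phi_i$, so that
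\begin{equation}
(L^{-1}E_\pm L)\,Y=Y\,(UE_\pm U^{-1}). \label{E}
\end{equation}
For the lower sign the $z^0$ term reads
\[
YJ_{-1}=\big(J_{-1}-\rho L_1(v)+\rho L_1(v-\e)\big)Y.
\]
By (\ref{S}) and (\ref{L1}), the bracket has matrix elements $S(v-\chi)J_{-1}$. Apply this to an eigenvector $|\lambda\rangle$ of $Y$. The states $|\lambda+\square\rangle$ have different eigenvalues of $H$, so each is again an eigenvector of $Y$, with the eigenvalue multiplied by $S(v-\chi_\square)$. By induction,
\begin{equation}
\D=L\,Y\,U,\qquad Y(v)|\lambda\rangle=y_\lambda(v)|\lambda\rangle. \label{gauss}
\end{equation}
For the upper sign, $L^{-1}E_+L=J_1+O(z)$, while the only positive power of $z$ in $UE_+U^{-1}$ is $-\rho z$. So (\ref{E}) gives
\begin{equation}
UE_+=\tilde EU,\qquad \tilde E=Y^{-1}J_1Y-\rho z=J_1-\rho U_1(v)+\rho U_1(v-\e)-\rho z. \label{toda}
\end{equation}

We can now identify the form in (\ref{Z}). For this form $H^\dagger=H$ and $J_1^\dagger=J_{-1}$, by (\ref{weights}) and (\ref{pieri}). Since $[[H,J_{\pm1}],J_{\pm n}]=\kappa nJ_{\pm(n+1)}$ for $n>0$, we get $J_n^\dagger=J_{-n}$ for all $n$. Setting $z^\dagger=z^{-1}$ and $v^\dagger=v$, we find $L^\dagger=U$ from (\ref{LU}), and so $\D^\dagger=\D$. This says that $W_n(v)^\dagger=W_{-n}(v+n\e)$, so the form is the Shapovalov form of the $W$ algebra.

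Next consider two nodes $a,b$ of ranks $k_a,k_b$, and a polynomial $g$ with $\deg g\leq k_a-k_b$. We allow $k_b=0$, in which case the Fock space is one dimensional and $Y^b=U^b=1$. Define
\begin{equation}
V|\mu\rangle=\sum_\lambda V_{\lambda\mu}|\lambda\rangle,\qquad V_{\lambda\mu}=Z_\mu B(\lambda,\mu){g[\lambda]\over g[\mu]},\qquad
h(v)=g(v){y_\mu(v+\e)\over y_\lambda(v)},
\end{equation}
with $\lambda$ on node $a$ and $\mu$ on node $b$. By (\ref{y}), $h=x+c/v+O(v^{-2})$, where $x$ and $c$ do not depend on $\lambda,\mu$. If $\deg g<k_a-k_b$ then $x=0$. Let $\hat h(v)=g(v)Y^a(v)^{-1}VY^b(v+\e)$ be the operator with matrix elements $h(v)V_{\lambda\mu}$. We claim that
\begin{equation}
U^a\,\big(1-xz^{-1}\big)\,V=\big(V-\hat h(v)z^{-1}\big)\,U^b. \label{key}
\end{equation}

We start with the one-box relations, which are the known recursions of \cite{KMZ,BMZ}. The poles of $h$ are at the addable boxes of $\lambda$ and the removable boxes of $\mu$. By (\ref{weights}), the residues of $hV_{\lambda\mu}$ at these two kinds of poles are
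\[
\gamma^-_{\lambda,\square}V_{\lambda+\square,\mu}\qquad\mbox{and}\qquad-V_{\lambda,\mu-\square}\gamma^-_{\mu-\square,\square}.
\]
The partial fraction expansion of $h$ therefore gives
\begin{equation}
J_1V-VJ_1=cV,\qquad U_1^a(v)V-VU_1^b(v)=xV-\hat h(v). \label{onebox}
\end{equation}

Put $G=V-\hat hz^{-1}$. We compute $\tilde E^aG-G\tilde E^b$. Its $z^1$ term is zero. By the second form of $\tilde E$ in (\ref{toda}) and by (\ref{onebox}), its $z^0$ term is
\[
cV+\rho\big(\hat h(v)-\hat h(v-\e)\big)+\rho\big(\hat h(v-\e)-\hat h(v)\big)=cV.
\]
By the first form of $\tilde E$, its remaining term is
\[
-g\,(Y^a)^{-1}z^{-1}(J_1V-VJ_1)Y^b=-c\,\hat hz^{-1}.
\]
Hence $\tilde E^aG=G(\tilde E^b+c)$. Using (\ref{toda}) and (\ref{onebox}), we see that both sides of (\ref{key}) solve the equation $\tilde E^aX=X(E_++c)$.

Suppose their difference is nonzero, and let $X_n(v)z^{-n}$ be its term with the smallest $n$. The $z^{1-n}$ term of the equation gives $X_n(v-\e)=X_n(v)$, so the rational function $X_n$ is constant. At $v=\infty$ both sides of (\ref{key}) equal $(1-xz^{-1})V$, so $X_n=0$. This contradiction proves (\ref{key}).

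\section{SU(2) Theory}

For a tail with one node we have $\Psi=V\vac$, with $k_b=0$ and $g=qP$. Equations (\ref{gauss}) and (\ref{key}) give
\begin{equation}
\D\,\Delta(z)\,\Psi=L\,\big(Y-qP(v)z^{-1}\big)\Psi. \label{one}
\end{equation}
Since $L=1+O(z)$, the only negative power of $z$ on the right is $-qP(v)z^{-1}\Psi$.

Let us take $N=2$, where $W^{(1)}=-J$ and $W^{(2)}=\phi_1\phi_2+\e\phi_1'$. The classical curve is $(v-J/2)^2=J^2/4-W^{(2)}$. There are three cases.

i) With no fundamental, $W^{(2)}_1\Psi=-q\Psi$, and all other positive modes annihilate $\Psi$. The right side of the curve starts with $q/z$, so $\Phi\sim z^{-3/2}$.

ii) With one fundamental, $J_1\Psi=q\Psi$ and $W_1^{(2)}\Psi=qm\Psi$, and the higher modes annihilate $\Psi$. The right side starts with $q^2/4z^2$, so $\Phi$ has a double pole with semisimple leading coefficient.

iii) With two fundamentals, $\Delta=1-q/z$ and
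\[
\big(W_n(v)-qW_{n-1}(v)\big)\Psi=-\delta_{n,1}\,q(v-m_1)(v-m_2)\Psi,\qquad n\geq1.
\]
This describes two regular punctures, at $z=0$ and $z=q$.

After the $U(1)$ current is removed, the first two cases are Gaiotto's states \cite{Gaiotto2}.

As a check on the conventions, consider one instanton. With $a_{12}=a_1-a_2$, the basis (\ref{pieri}) is
\[
|\square,\emptyset\rangle={1\over\kappa(a_{12}+\e)}\Big(\phi_{1,-1}+{\e\over a_{12}}\phi_{2,-1}\Big)\vac,\qquad
|\emptyset,\square\rangle=-{\phi_{2,-1}\vac\over\kappa a_{12}}.
\]
On this level $W_1(v)=-(v+\e-a_2)\phi_{1,1}-(v-a_1)\phi_{2,1}$. It maps the two states to $-(v-a_2)/a_{12}$ and $(v-a_1)/a_{12}$ times the vacuum. The sum is $-1$, as case i) requires.

\section{SU(N) Theory}

Equation (\ref{one}) holds for any $N$ and describes a single gauge group. Let us now consider a general tail. Define
\begin{equation}
F=\D\,\Delta(z)=\sum_nF_n(v)z^{-n},\qquad F^{(j)}(z)=\Delta(z)W^{(j)}(z).
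\end{equation}
If $p_r>0$ then $F=\D$. For $0\leq n,\alpha\leq r$ put
\begin{equation}
\Pi_n(v)=\prod_{j=0}^{n-1}g_{r-j}(v+j\e),\qquad T_\alpha(v)=(-1)^{r-\alpha}{F_{r-\alpha}(v)\over\Pi_{r-\alpha}(v)},
\end{equation}
and
\begin{equation}
\tau_\alpha={1\over\xi_{\alpha+1}\cdots\xi_r}\sum_I\prod_{\beta\in I}\xi_\beta.
\end{equation}
Here $I$ runs over the subsets of $\{1,\dots,r\}$ with $r-\alpha$ elements for which $\sum_{\beta\in I}p_\beta$ is smallest. If the $p_\beta$ are distinct then $\tau_\alpha=1$.

The Ward identities for a vector $\Xi$ in the completed Fock space are
\begin{equation}
\begin{array}{l}
F_n(v)\,\Xi=0\ \ (n>r),\qquad F_r(v)\,\Xi=(-1)^r\Pi_r(v)\,\Xi,\\[4pt]
T_\alpha(v)\,\Xi\ \mbox{is a polynomial in $v$ with leading term}\ \tau_\alpha v^{k_\alpha}\Xi\ \ (0<\alpha<r).
\end{array}\label{ward}
\end{equation}
They do not contain the inner Coulomb parameters $a^{(1)},\dots,a^{(r-1)}$.

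For $1\leq i\leq k_\alpha$, let $T_{\alpha,i}$ be the coefficient of $v^{k_\alpha-i}$ in the expansion of $T_\alpha(v)$ at infinity. It is a linear combination of $1$ and the modes $F^{(j)}_{r-\alpha}$. The identities (\ref{ward}) prescribe the top coefficients of $F_n(v)$ and its remainder modulo $\Pi_n(v)$. We write them as $C\,\Xi=0$ and call the operators $C$ constraints. Division with remainder shows that, up to a nonzero factor and terms of lower spin, each mode $F_n^{(j)}$ with $n>0$ is either a constraint or one of the $T_{\alpha,i}$ with $\alpha<r$. We write $T^I$ for monomials in the $T_{\alpha,i}$, in a fixed order with smaller $\alpha$ to the right.

We also need one differential equation. Let $A_\beta$ be the polynomial $A$ of node $\beta$, with $A_0=1$. Put $\theta_\beta=q_\beta\partial/\partial q_\beta$, $\theta_0=0$, $v_\beta=v+(r-\beta)\e$ and
\[
R_\beta(v)={A_\beta(v_\beta)\over A_{\beta-1}(v_\beta)}\prod_{\alpha<\beta}q_\alpha P_\alpha(v_{\alpha+1}),\qquad \deg R_\beta=k_1-p_1+p_\beta\leq k_1.
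\]
The equation is
\begin{equation}
\Big[T_1(v)+{\Pi_r(v-\e)\over\Pi_{r-1}(v)}L_1(v-\e)-\sum_{\beta=1}^rR_\beta(v)\Big(1-\kappa\,{\theta_\beta-\theta_{\beta-1}\over v^2}\Big)\Big]\Xi=O(v^{k_1-3}). \label{matone}
\end{equation}
At most two terms of $L_1(v)=-J_{-1}/v-[H,J_{-1}]/v^2-\dots$ contribute. Both belong to the $W$ algebra, since $[H,J_{-1}]=\frac12(J^2)_{-1}-W^{(2)}_{-1}+\e(N-1)J_{-1}$.

Finally, for $r\geq2$ let $\bar\Psi$ and $\bar F$ be the values of $\Psi$ and $F$ at $q_1=0$. They belong to the shorter tail with nodes $2,\dots,r$ and with $P_2(v)$ replaced by $P_2(v)A_1(v+\e)$. This tail has the same $p_2,\dots,p_r$. Let ${\cal M}$ be the space of descendants of $\bar\Psi$. It consists of finite sums of products of modes of $\bar F$ applied to $\bar\Psi$, with coefficients rational in $\e_1,\e_2$, the masses, $a^{(1)}$ and $q_2,\dots,q_r$. The coefficients may not depend on $a^{(2)},\dots,a^{(r)}$.

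Our result is that the following statements hold for every tail obeying (\ref{p}).

\medskip
\textbf{(A)} \emph{The state $\Psi$ satisfies (\ref{ward}) and (\ref{matone}).}

\medskip
\textbf{(B)} \emph{Take as scalars the ratios of power series in the couplings. A solution $\Xi$ of (\ref{ward}) is determined by the matrix elements $\langle0|T^I|\Xi\rangle$, where $T^I$ contains only the nodes $\alpha<r$, and these can be prescribed arbitrarily. Up to any given level, $\Xi$ equals a finite linear combination of states $\Psi$ with different inner Coulomb parameters.}

\medskip
\textbf{(C)} \emph{For $r=1$, $\Psi$ is the only solution of (\ref{ward}) with $\langle0|\Xi\rangle=1$. For $r\geq2$, $\Psi$ is the only solution of (\ref{ward}) and (\ref{matone}) of the form}
\begin{equation}
\Xi=\bar\Psi+\sum_{n\geq1}q_1^n\,\Xi_n,\qquad\Xi_n\in{\cal M}. \label{ansatz}
\end{equation}

By induction on $r$, (C) defines an irregular state for every tail using only the $W$ algebra, and identifies it with the instanton sum. The Shapovalov pairing of two such states is an irregular conformal block, and by (\ref{Z}) it equals $Z_{\rm inst}$. This is the AGT relation for the general $A$ type quiver.

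For example, take the tail $U(2)-U(3)$ without fundamentals, so that $(p_1,p_2)=(2,1)$. Then (A) says that $W_n(v)\Psi=0$ for $n>2$, that $W_2(v)\Psi=q_1q_2^2\Psi$, and that
\[
W_1(v)\Psi=-q_2\Big(A_1(v+\e)+q_1\big(v+{\rm tr}\,a^{(1)}-{\rm tr}\,a^{(2)}\big)+\e_1\e_2\,q_1{\partial\over\partial q_1}\Big)\Psi.
\]
This is a state of $W(gl_3)$ with one branch $v\sim q_2/z$ and two branches $v\sim\pm(q_1q_2/z)^{1/2}$.

\medskip
\emph{The classical limit.} Before the proofs, let us compare (\ref{ward}) with (\ref{higgs}). Set $\e_1=\e_2=0$ and read (\ref{ward}) as conditions on a commuting function $F(v,z)=\Delta(z)\det(v-z\Phi)$. For $0\leq n\leq r$ they give
\begin{equation}
\deg F_n=\deg\Pi_n+k_{r-n}=N-p_r-\dots-p_{r-n+1}, \label{deg}
\end{equation}
which is concave in $n$. Let $p>0$ be one of the $p_\alpha$, and put $z=t^p$, $v=u/t$. By the definition of $\tau_\alpha$, the leading term of $F$ in $t$ is a monomial times $\prod_{p_\alpha=p}(u^p-\xi_\alpha)$. Its nonzero roots are simple, so they extend to power series $u(t)$. This gives the first line of (\ref{higgs}). Only terms of relative order $t$ enter the constants $m_\alpha$. Hence, among the free coefficients of $F$, the $m_\alpha$ depend only on the $T_{\beta,1}$ with $p_\beta>0$.

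Now let $m$ be a mass on node $\beta$. For $\alpha\leq\beta$ the polynomial $\Pi_{r-\alpha}$ contains $(v-m)^{\beta-\alpha}$. So, with $T_0=1$ and nonzero constants $c_\alpha$,
\[
z^{r-\beta}F(m+zu,z)=\sum_{\alpha=0}^\beta c_\alpha T_\alpha(m)u^{\beta-\alpha}+O(z).
\]
This gives the second line of (\ref{higgs}). For generic $T_\alpha$ the roots $u$ are simple, and these branches are power series in $z$.

Conversely, suppose the roots behave as in (\ref{higgs}). The large roots fix the degrees (\ref{deg}) and the leading coefficients, and show that $z^rF$ is regular at $z=0$. The bounded roots put $z^rF$ in the ideal $(v-m,z)^\beta$ for each mass, which is the divisibility by $\Pi_n$. The classical identities are therefore equivalent to (\ref{higgs}).

\medskip
\emph{Proof of (A).} Let $V_\alpha$ be the operator of section 3 from node $\alpha-1$ to node $\alpha$, with $g=g_\alpha$. Then $\Psi=V_r\cdots V_1\vac$. Writing $y_\alpha$ for $y_{\lambda_\alpha}$, with $y_0=1$, the corresponding function is
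\[
h_\alpha(v)=g_\alpha(v){y_{\alpha-1}(v+\e)\over y_\alpha(v)}=\xi_\alpha v^{-p_\alpha}+\dots.
\]
The product of the factors $1-xz^{-1}$ for these operators is $\Delta(z)$. We use (\ref{gauss}) once and (\ref{key}) $r$ times, and obtain
\begin{equation}
F\,\Psi=L\,\Big\langle y_r(v)\big(1-h_r(v)z^{-1}\big)\cdots\big(1-h_1(v)z^{-1}\big)\Big\rangle. \label{master}
\end{equation}
The bracket denotes the sum (\ref{Psi}) with the given expression inserted. This expression is the generating function of $A_r$ $qq$-characters \cite{qq,KP}. It equals $\sum_{n=0}^r(-1)^n\Gamma_n(v)z^{-n}$, where
\begin{equation}
\Gamma_n(v)=y_r(v)\sum_{\alpha_0>\dots>\alpha_{n-1}}\ \prod_{j=0}^{n-1}h_{\alpha_j}(v+j\e). \label{Gamma}
\end{equation}
The term with $\alpha_j=r-j$ is $\Pi_n(v)y_{r-n}(v+n\e)$. For $n\geq0$, and with $L_0=1$, (\ref{master}) becomes
\begin{equation}
F_n(v)\Psi=\sum_{l=0}^{r-n}(-1)^{n+l}L_l(v-l\e)\big\langle\Gamma_{n+l}(v-l\e)\big\rangle. \label{modes}
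\end{equation}
Since $\Gamma_r=\Pi_r$, the first line of (\ref{ward}) follows.

In (\ref{Gamma}) we have $\alpha_j\leq r-j$, so $g_{r-j}$ divides $g_{\alpha_j}$. Thus each term of $\Gamma_n$ is $\Pi_n$ times a polynomial times a ratio of $y$ functions. For the same reason $\Pi_n(v)$ divides $\Pi_{n+l}(v-l\e)$. Fix a level and an order in the couplings. By (\ref{modes}), the poles of $F_n(v)\Psi/\Pi_n(v)$ can only come from the $y$ functions and the $L_l$, so their positions do not depend on the masses. On the other hand $F_n$ is a polynomial, so the poles can only be at zeros of $\Pi_n$, which all depend on the masses. Hence there are no poles.

By (\ref{p}), $\Gamma_n$ has the degree (\ref{deg}), and $\Gamma_n/\Pi_n$ has leading coefficient $\tau_{r-n}$. The terms with $l>0$ in (\ref{modes}) are smaller by at least $1+p_{r-n}$ powers of $v$. This proves (\ref{ward}). By (\ref{y}) the diagrams enter $\Gamma_n$ only at relative order $v^{-2}$, so the same estimate shows that
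\begin{equation}
T_{\alpha,1}\Psi\ \mbox{ is a scalar multiple of $\Psi$ whenever $p_\alpha>0$}. \label{scalar}
\end{equation}

For $n=r-1$, the sum (\ref{Gamma}) is over the omitted node $\beta$, and the products telescope:
\[
{\Gamma_{r-1}(v)\over\Pi_{r-1}(v)}=\sum_{\beta=1}^r{y_\beta(v_\beta)\over y_{\beta-1}(v_\beta)}\prod_{\alpha<\beta}q_\alpha P_\alpha(v_{\alpha+1}).
\]
Insert (\ref{y}), and replace $|\lambda_\beta|$ by $\theta_\beta$. Then (\ref{modes}) becomes (\ref{matone}), and (A) is proved.

\medskip
\emph{Proof of (B).} We first find the weak coupling limit of $T^I\Psi$, allowing all nodes $1\leq\alpha\leq r$ in $T^I$. The $T_{\alpha,i}$ are regular at $q_1=0$. There the first line of (\ref{ward}) for the shorter tail gives
\[
T_1(v)\bar\Psi=A_1\big(v+(r-1)\e\big)\bar\Psi,
\]
and the other $T_\alpha$ become those of the shorter tail. The $T_{1,i}$ stand on the right in $T^I$, so they are replaced by numbers. We then set $q_2=0$, and so on. At the last step $\Psi$ becomes $\vac$, and $W_0(v)\vac=A_r(v)\vac$. The result is
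\begin{equation}
\lim_{q_r\to0}\cdots\lim_{q_1\to0}T^I\Psi=t^I\vac, \label{limit}
\end{equation}
where $t_{\alpha,i}$ is the coefficient of $v^{k_\alpha-i}$ in $A_\alpha(v+(r-\alpha)\e)$.

The $t_{\alpha,i}$ are algebraically independent. It follows that the functions $\langle0|T^I|\Psi\rangle$ with only $\alpha<r$ satisfy no linear relation whose coefficients are independent of the inner Coulomb parameters. Indeed, in such a relation we could take the lowest power of $q_1$ in the coefficients, then of $q_2$, and so on, and get a relation among the $t^I$.

Let $Q$ be the space of bra vectors of finite level, divided by the span of all $\langle w|C$ with $C$ a constraint. The solutions of (\ref{ward}) are exactly the linear forms on $Q$. By fact i), the bra vectors are spanned by products of modes applied to $\langle0|$. We filter them by the total spin of the product. A commutator lowers the total spin. A mode $W_n^{(j)}$ with $n\leq0$ can be moved to the left, where it gives zero or a number. So modulo lower spin, every bra is a commutative polynomial in the $W^{(j)}_n$ with $n>0$.

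A triangular change of variables replaces these modes by the $F^{(j)}_n$, and then by the constraints and the $T_{\alpha,i}$ with $\alpha<r$. A constraint can be moved to the right, where it gives zero in $Q$. By induction on the spin, the $\langle0|T^I$ span $Q$. We have just seen that they remain independent when paired with $\Psi$, so they form a basis. This is the first claim of (B).

It also follows that a bra which annihilates $\Psi$ for all inner Coulomb parameters is zero in $Q$, and so annihilates every solution. On the finite dimensional space of states up to a given level, this is the second claim.

\medskip
\emph{Proof of (C).} The case $r=1$ follows from (B), so let $r\geq2$. We first show that $\Psi$ has the form (\ref{ansatz}). Put ${\cal V}=V_r\cdots V_2$. Then
\[
\Psi=\sum_\mu g_1[\mu]\,{\cal V}|\mu\rangle,\qquad{\cal V}\vac=\bar\Psi,
\]
and $g_1[\mu]$ is $q_1^{|\mu|}$ times an allowed coefficient. It is enough to prove that ${\cal V}|\mu\rangle\in{\cal M}$, and we use induction on $|\mu|$. Let $U^{(1)}$ be the lowering factor of node $1$. Stopping the derivation of (\ref{master}) one step earlier gives
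\begin{equation}
\bar F\,{\cal V}\,(U^{(1)})^{-1}|\mu\rangle=L\,\Big\langle y_r\big(1-h_rz^{-1}\big)\cdots\big(1-h_2z^{-1}\big)\Big\rangle_\mu, \label{partial}
\end{equation}
where the insertion is now made in ${\cal V}|\mu\rangle$, and $y_1=y_\mu$.

Take the coefficient of $z^{-(r-2)}$. Since $U^{(1)}$ does not raise the level, the induction hypothesis shows that the left side is a rational function of $v$ with values in a finite dimensional subspace of ${\cal M}$. On the right, one term is $(-1)^r\Pi_{r-2}(v)\langle y_2(v+(r-2)\e)\rangle_\mu$. By (\ref{Gamma}) and (\ref{modes}), every other term contains $h_2(v+(r-3)\e)$, and hence the factor $y_\mu(v+(r-2)\e)$.

Now set $v+(r-2)\e=\chi_\square$, for a box $\square$ which can be added to $\mu$. This factor vanishes, and the remaining factors are regular there because their poles do not depend on $a^{(1)}$. So $\langle y_2(\chi_\square)\rangle_\mu\in{\cal M}$. By (\ref{weights}),
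\[
\langle y_2(\chi_\square)\rangle_\mu={Z_\mu\,g_2(\chi_\square)\over Z_{\mu+\square}}\,{\cal V}|\mu+\square\rangle,
\]
and the induction is complete.

For uniqueness we use the following fact, proved in appendix I. \emph{A vector in ${\cal M}$ which satisfies (\ref{ward}) at $q_1=0$ is obtained by applying to $\bar\Psi$ a polynomial in the $T_{\alpha,1}$ with $\alpha\geq2$ and $p_\alpha>0$.} By (\ref{scalar}) such a vector equals $\sigma\bar\Psi$ for a scalar $\sigma$. Multiplication by $\sigma$ preserves ${\cal M}$, because it commutes with the modes.

Let $\Xi$ be a solution of the form (\ref{ansatz}). The constraints are polynomial in $q_1$, so the lowest term of $\Xi-\Psi$, say at order $q_1^n$, satisfies (\ref{ward}) at $q_1=0$. It is therefore $q_1^n\sigma_n\bar\Psi$. Subtracting $q_1^n\sigma_n\Psi$ and repeating, we find $\Xi=\sigma\Psi$ with a scalar series $\sigma=1+O(q_1)$.

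Both $\Psi$ and $\sigma\Psi$ satisfy (\ref{matone}). The coefficient of $v^{k_1-2}$ then gives
\[
\sum_\beta R_\beta^0\,(\theta_\beta-\theta_{\beta-1})\,\sigma=0,
\]
where $R^0_\beta$ is the coefficient of $v^{k_1}$ in $R_\beta$. Here $R_1^0=1$, and the other $R_\beta^0$ are divisible by $q_1$. If $\sigma_nq_1^n$ were the lowest term of $\sigma-1$, this equation would give $n\sigma_n=0$. Hence $\sigma=1$, and (C) is proved.

\section{Conclusion}

We have attached an irregular state of the $W_N$ algebra to every singularity in the classification of \cite{NX}, and proved that it equals the instanton sum of the corresponding tail. Each part of the classical data has an exact counterpart. The fractional pole orders become the degree conditions on $F_n(v)$. A mass with degeneracy $\beta$ becomes a string of $\beta$ zeros of $\Pi_r(v)$, spaced by $\e$. The free coefficients of the spectral curve become the operators $T_{\alpha,i}$, with $k_\alpha-1$ Coulomb parameters and one bifundamental mass for each inner node.

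Our statements concern generic parameters and formal power series. We have not studied resonant values of the parameters or convergence. It would be interesting to expand the same Ward identities in another degeneration limit, where no instanton sum is available. It would also be interesting to find the analogue of (\ref{key}) for asymptotically free quivers with $SO$ and $USp$ groups.

\begin{flushleft}
\textbf{Appendix I}
\end{flushleft}

Here we prove the fact used for uniqueness in (C). The idea is to pass to the classical limit, where the constraints generate enough Hamiltonian flows to change every coefficient of the spectral curve other than the masses. We set $q_1=0$ throughout and write $F$ for $\bar F$. Put $\e_1=\hbar$ at fixed $\e_2/\e_1$. Let ${\cal R}$ be the ring of allowed coefficients which are regular at $\hbar=0$, and let ${\cal M}_{\cal R}\subset{\cal M}$ consist of the descendants with coefficients in ${\cal R}$.

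We first describe the commutators. By Wick's theorem, the singular part of $W^{(i)}(z)W^{(j)}(w)$ is $\kappa$ times a differential polynomial in the $\phi_l$. It has degree less than $i+j$, and its coefficients are polynomial in $\e_1,\e_2$. By fact i) it can be rewritten in terms of the $W^{(l)}$. At $\hbar=0$ these are, up to sign, the elementary symmetric functions of the $\phi_l$, which together with their derivatives are algebraically independent. So the rewritten expression has total spin less than $i+j$ and coefficients in ${\cal R}$. Its value at $\hbar=0$ comes from single contractions, and is the free field Poisson bracket.

The fields $F^{(j)}(z)$ are mutually local, and $F^{(j)}(z)\bar\Psi$ has a pole of finite order at $z=0$. By locality the same holds with $\bar\Psi$ replaced by any vector of ${\cal M}$. Therefore the modes of normally ordered products of the $F^{(j)}$ act on ${\cal M}$ by finite sums. After multiplication by a power of $\Delta$, the operator product relations become relations among such products with Laurent polynomial coefficients. On ${\cal M}$ both sides are Laurent series in $z$, so we can divide by $\Delta$ again, expanding $1/\Delta$ at $z=0$. We conclude that on any vector of ${\cal M}$, the commutator $[F_m^{(i)},F_n^{(j)}]$ is $\kappa$ times a finite ${\cal R}$-linear combination of products of lower total spin.

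Call the $F_n^{(j)}$ with $n<0$ and the $T_{\alpha,i}$ with $2\leq\alpha\leq r$ the free modes. Every other mode is, up to an invertible factor and terms of lower spin, a constraint of the shorter tail, and these constraints annihilate $\bar\Psi$. Order the monomials in the free modes with the negative modes on the left and $T^I$ on the right. By induction on the spin, as in the proof of (B), the ordered monomials applied to $\bar\Psi$ span ${\cal M}_{\cal R}$. They are linearly independent. Indeed, by (\ref{limit}) for the shorter tail, their weak coupling limits are the independent functions $t^I$ times the standard basis vectors of the Verma module.

Hence ${\cal M}_{\cal R}/\hbar{\cal M}_{\cal R}$ is the polynomial ring in the free modes. This is the ring of functions on the affine space ${\cal Z}$ of classical solutions $F(v,z)$ for the shorter tail. The modes act on it by multiplication. For a constraint $C$, commuting $C$ to the right shows that $C/\kappa$ acts as the Poisson bracket $\{C,\cdot\}$.

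The identities (\ref{ward}) of the original tail at $q_1=0$ are those of the shorter tail, except that the coefficients $T_{1,i}$ are not prescribed. Classically they define a larger affine space ${\cal Z}^+\supset{\cal Z}$, in which the masses $a^{(1)}$ of the shorter tail may vary. Suppose a polynomial $f$ on ${\cal Z}$ has zero bracket with all the constraints defining ${\cal Z}^+$. We claim that $f$ depends only on the $T_{\alpha,1}$ with $p_\alpha>0$.

Take a generic point of ${\cal Z}$, and let $v_1,\dots,v_N$ now denote the roots of $F(v,z)$. By the classical analysis of section 5, each branch has a local coordinate $t=z^{1/p_\alpha}$ or $t=z$. Along any tangent vector to ${\cal Z}^+$, the variation $\delta v$ at fixed $z$ is a power series in $t$ on every branch. Along a tangent vector to ${\cal Z}$ which keeps the $T_{\alpha,1}$ with $p_\alpha>0$ fixed, $\delta v$ also has no constant term.

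Choose on each branch a power series $\eta(t)$ without constant term, and let $\eta_i$ be its value on the root $v_i$. Since $\delta v=-\delta F/\partial_vF$, there are Laurent series $f_j(z)$ such that
\begin{equation}
\Res_{z=0}\sum_{i=1}^N\eta_i\,\delta v_i\,{dz\over z}=\Res_{z=0}\sum_{j=1}^Nf_j\,\delta F^{(j)}\,{dz\over z} \label{ham}
\end{equation}
for all variations. The left side vanishes on tangent vectors to ${\cal Z}^+$. So, up to a constant, the Hamiltonian $\Res\sum_jf_jF^{(j)}dz/z$ is a linear combination of the constraints defining ${\cal Z}^+$. The combination may be infinite, but only finitely many of its terms have nonzero bracket with $f$, because the poles of $F$ have bounded order on ${\cal Z}$.

For the free field bracket, a Hamiltonian with differential (\ref{ham}) generates the flow
\[
\delta v_i=z\partial_z\eta_i.
\]
In terms of $F$ and the $f_j$ this is an identity between differential polynomials, so it also holds when the roots contain fractional powers of $z$. Every power series in $t$ without constant term has the form $z\partial_z\eta$. Thus $f$ is annihilated by every tangent vector to ${\cal Z}$ which keeps the $T_{\alpha,1}$ with $p_\alpha>0$ fixed. This holds at a generic point, and the claim follows.

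Finally, let $\Xi\in{\cal M}$ satisfy (\ref{ward}) at $q_1=0$, and expand it in the ordered monomials. Subtract the terms which contain only the $T_{\alpha,1}$ with $p_\alpha>0$, including the constant term. By (\ref{scalar}) they give a scalar multiple of $\bar\Psi$, so the remainder is still a solution. If the remainder were nonzero, we could multiply it by a power of $\hbar$ so that it lies in ${\cal M}_{\cal R}$ and has a nonzero value $f$ at $\hbar=0$. This $f$ would have zero bracket with the constraints, and each of its monomials would contain some other free mode. That contradicts the claim, so the remainder is zero.

\end{document}
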